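\documentclass[11pt]{amsart}
\usepackage{amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\ol}{\overline}
\newcommand{\bo}{\mathbin{\bar\otimes}}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\sech}{sech}

\begin{document}

\title[Complete reduction algebras]{Complete reduction algebras are similar to von Neumann algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
An algebra of Hilbert space operators has the complete reduction property if every invariant subspace of its infinite ampliation has an invariant complement. We prove Gifford's conjecture that a unital weak-* closed algebra has this property if and only if it is similar to a von Neumann algebra. The similarity is controlled by the projection constant alone. In particular, every such algebra is hyperreflexive.
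\end{abstract}

\maketitle

\section{Introduction and preliminaries}

An algebra $\mathcal S\subseteq\mathrm B(H)$ has the \emph{complete reduction property} if every closed subspace of $H^\infty=H\otimes\ell^2$ that is invariant for $\mathcal S\otimes1$ is the range of a bounded idempotent commuting with $\mathcal S\otimes1$. Taking direct sums of subspaces shows that these idempotents can be chosen with a common bound $K$. We then say that $\mathcal S$ has \emph{projection constant} at most $K$.

A basic aim of the theory of nonself-adjoint operator algebras is to recover an algebra from its invariant subspaces. Arveson's hyperreflexivity \cite{Arv75} is one form of this aim. It asks for an estimate
\[
\mathrm{dist}(T,\mathcal S)\le C\sup\{\|P^\perp TP\|\mid P\in\mathrm{Lat}(\mathcal S)\},\quad T\in\mathrm B(H).
\]
Fuller and Kennedy \cite{FK13} obtained this estimate for the algebra generated by an isometric tuple, by separating a von Neumann part from an analytic part. For these algebras the self-adjoint case can be recognized from the lattice: it occurs exactly when every invariant subspace reduces \cite{Ken13}. The estimate for arbitrary von Neumann algebras came with the recent solution of Kadison's similarity problem \cite{OAI26}.

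This leaves the problem of recognizing, from its invariant subspaces, when a general algebra is a von Neumann algebra up to similarity. In finite dimensions, Wedderburn's theorem says that complete reducibility is the answer. In infinite dimensions an ampliation is needed, since there are operators with no invariant subspaces (see \cite{Q26}). Gifford conjectured in \cite[Conjecture 2.2.8]{Gif97} that the complete reduction property is sufficient. He proved this for algebras containing enough compact operators \cite[Theorem 4.3.14]{Gif97}, see also \cite{Gif06}. For the related total reduction property, Marcoux and Popov \cite{MP16} settled the commutative case, and Clou\^atre and Marcoux \cite{CM16} studied residually finite-dimensional algebras. The analogous statement for norm closed algebras is false, by an example of Choi, Farah and Ozawa \cite{CFO14}.

Our main result proves the conjecture, with no assumption of separability.

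\begin{thm}\label{thm:intro}
Let $\mathcal S\subseteq\mathrm B(H)$ be a weak-* closed algebra with the complete reduction property and projection constant at most $K$. Then there is an invertible operator $S$ such that $S\mathcal SS^{-1}$ is self-adjoint and $\|S\|\|S^{-1}\|\le C(K)$, where $C(K)$ depends only on $K$.
\end{thm}

The converse is clear. The proof does not use \cite{OAI26}. Its main task is to develop enough modular theory for an algebra that has no involution.

Sections \ref{sec:structure} and \ref{sec:criteria} contain the basic structure theory and two criteria for similarity. In Section \ref{sec:weyl} we prove an analogue of Weyl's inequality between eigenvalues and the trace norm. Section \ref{sec:trace} treats algebras with a trace, and Section \ref{sec:flow} treats algebras with a modular flow. In Section \ref{sec:positive} we use almost extremal cases of the Weyl inequality to find a substitute for a positive functional. In Section \ref{sec:tomita} we construct its modular flow, and in Section \ref{sec:main} we finish the proof.

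We write elements of the Banach dual $H^*$ on the left, and set $\omega_{\alpha,\beta}(x)=\beta x\alpha$ for $\alpha\in H$ and $\beta\in H^*$. \emph{Normal} means weak-* continuous. A \emph{module} over an operator algebra is a Hilbert space with a unital completely bounded representation, and submodules are closed. The letters $c$ and $C$ denote positive constants. In Sections \ref{sec:structure}--\ref{sec:weyl} they depend only on $K$ and on the completely bounded norms of the modules involved.

We use two standard results, for which see \cite{Pau02}. A unital completely bounded representation $\pi$ of a C*-algebra is similar to a *-representation, with condition number at most $\|\pi\|_{cb}$ \cite{Haa83}. A normal completely bounded map from a von Neumann algebra on $H$ into $\mathrm B(H)$ has the form $y\mapsto W(y\otimes1)V$.

\section{The structure of complete reduction algebras}\label{sec:structure}

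It is convenient to treat an algebra and its commutant together. The elementary facts at the start of this section largely go back to \cite{Gif97}. We prove them in the form that we need.

\begin{defn}
A \emph{$K$-system} $(A,B,H)$ consists of commuting unital weak-* closed algebras $A$ and $B$ on $H$ such that every $B$-submodule of $H^\infty$ is the range of an idempotent in $A\bo\mathrm B(\ell^2)$ of norm at most $K$.
\end{defn}

Let $M(H)=H\otimes\ell^2\otimes\ell^2$, regarded as a space of matrices over $H$. The algebra $M(A)=A\bo\mathrm B(\ell^2)$ acts through the row index and $M(B)$ acts through the column index. This is again a $K$-system, called the \emph{amplification}.

\begin{lem}\label{lem:symmetry}
If $(A,B,H)$ is a $K$-system, then $A=B'$, and $(B,A,H)$ is a $K$-system.
\end{lem}
\begin{proof}
Let $T\in B'$ have small norm, and let $e\in M_2(A)$ be an idempotent of norm at most $K$ onto its graph. Then $e_{11}=1-e_{12}T$ is invertible in $A$, and $T=e_{21}e_{11}^{-1}\in A$.

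After replacing $B$ by $B\bo\mathrm B(\ell^2)$, it remains to complement an $A$-submodule $Z\subseteq H$. Let $\alpha$ and $\beta$ be finite tuples from $Z$ and from its annihilator. By compactness, it suffices to find $b\in B$ with $\|b\|\le K$, $b\alpha=\alpha$ and $\beta b=0$. If there is none, the Hahn--Banach theorem gives tuples $\nu,\theta$ and square summable sequences $\zeta,\zeta'$ with
\[
\omega_{\alpha,\theta}+\omega_{\nu,\beta}+\omega_{\zeta,\zeta'}=0\text{ on }B,\qquad|\theta\alpha|>K\|\zeta\|\|\zeta'\|.
\]
Put $v=(t\alpha,\nu/t,\zeta)$, $w=(\theta/t,t\beta,\zeta')$, $v_0=(t\alpha,0,0)$ and $w_0=(0,t\beta,0)$. Let $e$ be an idempotent over $A$ onto $\ol{Bv}$ of norm at most $K$. Then $ev=v$, $we=0$ and $w_0ev_0=0$. Hence $(w-w_0)(1-e)(v-v_0)=-\theta\alpha$. Since $\|1-e\|\le K$, letting $t\to\infty$ gives a contradiction.
\end{proof}

Say that $y$ is a \emph{quasi-inverse} of $x$ at level $t>0$, with constant $K$, if
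\[
t\|y\|,\quad\|xy\|,\quad\|yx\|,\quad\|1-xy\|,\quad\|1-yx\|,\quad t^{-1}\|x-xyx\|
\]
are all at most $K$. An idempotent onto the graph of $x/t$ has the form
\begin{equation}\label{eq:graph}
\begin{pmatrix}1\\x/t\end{pmatrix}\begin{pmatrix}1-yx&ty\end{pmatrix}.
\end{equation}
Thus in a $K$-system, all matrices over $A$ and over $B$ have quasi-inverses at every level.

\begin{lem}\label{lem:modules}
Let $B$ be a unital operator algebra whose finite matrices have quasi-inverses at every level, with constant $K$. If $\pi$ makes $X$ a $B$-module, then $(\pi(B)',\ol{\pi(B)}^{w*},X)$ is a $K\|\pi\|_{cb}$-system.
\end{lem}
\begin{proof}
Replace $X$ by $X^\infty$. Let $Y$ be a submodule, let $\zeta\in X^n$, and put $K'=K\|\pi\|_{cb}$. We seek $\nu\in Y^n$ such that
\[
\|v+x\nu\|^2\le K'^2\|v+x\zeta\|^2
\]
for all $v\in Y$ and all rows $x$ over $B$. A positive combination of these inequalities has the same form, with $v\in Y^m$ and $x$ a matrix. It holds up to an arbitrarily small error for $\nu=-yv$, where $y$ is a quasi-inverse of $x$ at a small level, because
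\[
v+x\nu=(1-xy)(v+x\zeta)-(x-xyx)\zeta.
\]
The inequalities are convex, and finitely many of them bound $\nu$. By separation and weak compactness they have a common solution. Then $v+x\zeta\mapsto v+x\nu$ is a module projection onto $Y$, of norm at most $K'$, defined on the submodule generated by $Y$ and the $\zeta_i$. Take a weak limit as $\zeta$ increases.
\end{proof}

In particular, for a system $(A,B,H)$, maps between $B$-modules have quasi-inverses that are module maps. The lemma also defines the \emph{ultraproduct} of $K$-systems $(A_n,B_n,H_n)$. This is the $K$-system formed by the weak-* closure of the ultraproduct of the $A_n$, acting on the ultraproduct of the $H_n$, and its commutant.

If $y_t$ is a quasi-inverse of $x$ at level $t$, then as $t\to0$, weak-* cluster points of $xy_t$ and $1-y_tx$ are idempotents onto $\ol{\mathrm{ran}}\,x$ and $\ker x$. Cluster points of bounded idempotents onto a monotone net of subspaces are idempotents onto the limit. It follows that every weak-* closed right ideal of $A$ is $eA$ for an idempotent $e$, and likewise for left ideals.

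If $e\in A$ and $e'\in B$ are idempotents with the same range, then $e=ee'=e'$. So subspaces invariant for both algebras, and weak-* closed ideals, correspond to central idempotents $z$. We call the system on $zH$ a \emph{summand}. The symmetries $1-2z$ form a bounded abelian group, so a similarity of condition number at most $C$ makes every $z$ self-adjoint.

The next lemma gives a substitute for the logarithm of a positive operator. It is modelled on the operator $\Omega$ of Rochberg and Weiss \cite{RW83}.

\begin{lem}\label{lem:log}
Let $(A,B,H)$ be a $K$-system. Let $X$ be a $B$-module and let $d\ge1$ be a bounded operator on $X$. Regard $X$ with the norm $\|d\zeta\|$ as a second module. There is a module map $\Omega:X\to X$ such that, whenever $\theta$ and $\theta-\re z$ lie in $[\frac14,\frac34]$,
\begin{equation}\label{eq:log}
\|d^\theta(\Omega-\log d)d^{-\theta}\|\le C,\qquad\|d^{\theta-z}e^{z\Omega}d^{-\theta}\|\le e^{C|z|}.
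\end{equation}
\end{lem}
\begin{proof}
Let $x$ be the identity map from the first module to the second, and take a bounded idempotent \eqref{eq:graph} with $t=e^j$ and $y=y_j$. It differs from the orthogonal projection by a bounded map from the orthogonal complement of the graph into the graph. With $s_j=e^{-j}d$, this gives
\[
y_j=s_j^2(1+s_j^2)^{-1}+(1+s_j^2)^{-1/2}Z_js_j(1+s_j^2)^{-1/2},\qquad\|Z_j\|\le C.
\]
Put $\Omega=\sum_{0\le j\le\log\|d\|}y_j$. The first terms sum to $\log d+O(1)$. After conjugation by $d^\theta$, the second terms have a bounded sum by the Cauchy--Schwarz inequality, since $\sum_js_j^{2\theta}(1+s_j^2)^{-1}$ and $\sum_js_j^{2-2\theta}(1+s_j^2)^{-1}$ are bounded. The second estimate follows by applying Gronwall's inequality to $d^{\theta-rz}e^{rz\Omega}d^{-\theta}$, $0\le r\le1$.
\end{proof}

\begin{lem}\label{lem:iso}
Isomorphic $B$-modules admit an isomorphism of condition number at most $C$.
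\end{lem}
\begin{proof}
An isomorphism of condition number $D$ puts us in the setting of Lemma \ref{lem:log} with $1\le d\le D$. By \eqref{eq:log}, $\|de^{-\Omega/2}\|\le CD^{1/2}$ and $\|e^{\Omega/2}d^{-1}\|\le C$. So $D$ can be replaced by $CD^{1/2}$, and we iterate.
\end{proof}

\begin{lem}\label{lem:cut}
Let $f$ be a map between $B$-modules with $\|f\|\le1$.
\begin{enumerate}
\item For every $\eps_0>0$ there is $\delta>0$, depending only on $\eps_0$ and the usual constants, such that if $f$ is not bounded below by $\delta$, then $\|f|_Y\|\le\eps_0$ for some nonzero submodule $Y$.
\item If $\|f\|=1$, then $f$ is bounded below by $c$ on a nonzero submodule.
\end{enumerate}
\end{lem}
\begin{proof}
Suppose that $f$ and $v$ are module maps of norm at most $C$, with $\|fv\|\le\eps=e^{-L}$ and $\eps$ small. We first perturb them by $C\eps^{1/6}$ so that their product has norm at most $\eps^2$. Apply Lemma \ref{lem:log} with $d=(1+\eps^{-2}f^*f)^{1/2}$. Note that $\|d\|\le C/\eps$, $\|dv\|\le C$ and $\|fd^{-3/4}\|\le C\eps^{3/4}$. Let
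\[
F_a(w)=\frac1{2\pi i}\int_{\re z=1/2}e^{z(w-a)+z^2}\frac{dz}z=\frac1{2\sqrt\pi}\int_{-\infty}^{w-a}e^{-s^2/4}\,ds.
\]
The integral over $\re z=-1/2$ is $F_a-1$. Hence \eqref{eq:log} gives
\[
\|f(1-F_{2L/3}(\Omega))\|\le C\eps^{1/2}e^{L/3},\qquad\|F_{L/3}(\Omega)v\|\le Ce^{-L/6}.
\]
Both bounds equal $C\eps^{1/6}$. The function $F_{2L/3}(1-F_{L/3})$ is $O(e^{-cL^2})$ on any fixed horizontal strip, and $d^{1/2}\Omega d^{-1/2}$ is a bounded perturbation of $\log d$. By Cauchy's formula, the product of $fF_{2L/3}(\Omega)$ and $(1-F_{L/3}(\Omega))v$ has norm at most $C\eps^{-1/2}Le^{-cL^2}\le\eps^2$. Iterating, we obtain $f'$ and $v'$ within $C\eps^{1/6}$ of $f$ and $v$, with $f'v'=0$.

For (1), take $v=1-yf$, with $y$ a quasi-inverse at level $\sqrt\delta$. Then $\|v\|\ge1/2$ and $\|fv\|\le C\sqrt\delta$, so $Y=\ker f'$ works. For (2), let $y$ be a quasi-inverse at a small fixed level $t$. Since $\|(1-fy)f\|\le Ct$, part (1) gives a nonzero submodule $Y'$ on which $\|1-fy\|\le1/2$. Take $Y=yY'$.
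\end{proof}

We write $\|\zeta\|_h^2=\langle h\zeta,\zeta\rangle$ for a positive invertible operator $h$.

\begin{lem}\label{lem:basic}
Let $(A,B,H)$ be a $K$-system.
\begin{enumerate}
\item An injective completely bounded representation of $A$ is completely bounded below by $c$. Hence the range of a normal completely bounded representation is weak-* closed and completely isomorphic to a summand of $A$.
\item A nonzero map $V$ on $H$ that is both an $A$-module map and a $B$-module map is bounded below by $c\|V\|$ on a nonzero summand.
\item There is $C_0=C_0(K)$ with the following property. Suppose that $B$ acts completely contractively on $(H,\|\cdot\|_h)$, and that $e\in A$ is an idempotent with $\ol{AeH}=H$. Then the weak operator closure of the sums $\sum c_i^*hc_i$, $c_i\in eA$, contains an operator between $1$ and $C_0$.
\end{enumerate}
\end{lem}
\begin{proof}
(1) Let $x\in M_n(A)$ have norm one. By Lemma \ref{lem:cut}(2), there is a nonzero idempotent $e$ with $e=wxe$ and $\|e\|,\|w\|\le C$. Thus $1\le\|\pi(e)\|\le C\|\pi(x)\|$.

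(2) Choose a nonzero $B$-submodule $Y$ on which $V$ is bounded below by $c\|V\|$, and let $zH=\ol{AY}$. If the conclusion fails on $zH$ with a sufficiently small constant, then Lemma \ref{lem:cut}(1), applied to $A$, gives a nonzero $A$-submodule $Z\subseteq zH$ with $Y\cap Z=0$. An idempotent in $B$ onto $Z$ then annihilates $Y$, and hence $zH$. This is absurd.

(3) If the conclusion fails for $C_0$, separation gives $\zeta_1,\zeta_2\in H^n$ with $\|\zeta_1\|^2>C_0\|\zeta_2\|^2$ and $\|x\zeta_1\|_h\le\|x\zeta_2\|_h$ for all $x\in eA$. The action of $B$ on $(eH,\|\cdot\|_h)$ is injective, and forms a $K$-system with $eAe$. So the $eAe$-module map $x\zeta_2\mapsto x\zeta_1$ is implemented by some $b\in M_n(B)$, with $\|b\|\le C$ by (1). The common kernel of $eA$ is a summand $zH$ with $ze=0$, so it is zero. Hence $\zeta_1=b\zeta_2$ and $C_0<C^2$.
\end{proof}

For idempotents $e\in A$ and $e'\in B$, the algebras $eAe$ and $e'Be'$ form a system on $ee'H$, by Lemmas \ref{lem:modules} and \ref{lem:basic}(1). We call it a \emph{corner}.

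\section{The criteria for similarity}\label{sec:criteria}

Call a system \emph{good} if $A$ is completely isomorphic, as an algebra, to a C*-algebra. By \cite{Haa83}, this means that $A$ is similar to a von Neumann algebra, so the condition is symmetric in $A$ and $B$. Since $B|_{eH}$ is isomorphic to a summand of $B$, a system with a nonzero good corner has a nonzero good summand.

The next proof uses a minimal set argument of the kind introduced by Christensen and Sinclair \cite{CS95}. Let $H^I$ be a multiple of $H$. For operators $h$ on $H$ and $k$ on $H^I$, let $\mathcal K(h,k)$ be the weak operator closure of the pairs $(\sum c_i^*hc_i,\sum c_i^*kc_i)$, where $(c_i)$ is a finite sequence in $A$.

\begin{lem}\label{lem:flat}
Let $(A,B,H)$ be a $K$-system, $P$ a positive invertible operator on $H^I$, and $W:H^I\to H$ a surjective $A$-module map. There is $(h,k)\in\mathcal K(1,P)$ with $1\le h\le C_0$ and the following property. Give $H$ and $H^I$ the norms defined by $h$ and $k$, and let $\dagger$ denote the adjoint. For each nonzero $y\in A$ there are $t>0$ and a vector $\nu$ in an ultrapower of $(H^I)^\infty$ such that
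\[
yW\nu\ne0,\qquad W^\dagger Wx\nu=tx\nu,\quad x\in A.
\]
\end{lem}
\begin{proof}
On $\mathcal K(1,P)$, the operators $k$ and $h\otimes1$ are comparable with a fixed constant. Average $(1,P)$ over the central symmetries, obtaining $(h_0,k_0)$. Central idempotents are orthogonal for every pair in $\mathcal K(h_0,k_0)$.

Call $(h',k')$ a descendant of $(h,k)$ if it belongs to $\mathcal K(h,k)$ and $1\le h'\le C_0$. This relation is transitive. The descendants of a pair form a compact set, which is nonempty by Lemma \ref{lem:basic}(3). By Zorn's lemma, there is a descendant $(h,k)$ of $(h_0,k_0)$ that is a descendant of each of its descendants. For a central idempotent $z$, the squared norm $t_z$ of $zW$ cannot increase on passing to a descendant. It is therefore the same for all descendants of $(h,k)$.

Choose a nonzero $B$-submodule $Y$ on which $y$ is bounded below. Let $zH=\ol{AY}$ and $t=t_z$. Fix a finite set $F\subseteq A$ containing $1$. Apply Lemma \ref{lem:basic}(3) to $\sum_{x\in F}x^*hx$ and an idempotent onto $Y+(1-z)H$. This gives columns $c_j$ for which $\sum_{x\in F}(xc_j)^*(h,k)(xc_j)$ converges to a descendant. Choose $\nu_0\in zH^I$ at which $W$ almost attains the norm $\sqrt t$ for that descendant. For large $j$, a scalar multiple $\nu_F$ of $c_j\nu_0$ satisfies $\|W\nu_F\|_h=1$, the entries of $W\nu_F$ lie in $Y$, and
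\[
\sum_{x\in F}\bigl(t\|x\nu_F\|_k^2-\|Wx\nu_F\|_h^2\bigr)
\]
is as small as we please. Since $t-W^\dagger W\ge0$ on $zH^I$, an ultralimit of these vectors has the required properties.
\end{proof}

\begin{prop}\label{prop:uniform}
Suppose that $(A,B,H)$ is a $K$-system both for the given norm and for $\|\cdot\|_P$. Then there is an invertible $g\in A$ such that
\[
C^{-1}\|x\|\le\|gxg^{-1}\|_P\le C\|x\|
\]
for all matrices $x$ over $A$. In particular, a good $K$-system can be made self-adjoint by a similarity of condition number at most $C(K)$.
\end{prop}
\begin{proof}
Apply Lemma \ref{lem:flat} with $W=1$. On each subspace $\ol{A\nu}$ the two inner products are proportional. The direct sum of these subspaces is an injective representation of $A$ that is completely contractive for both $h$ and $k$. We have a $K$-system for either inner product, by Lemma \ref{lem:modules}. So by Lemma \ref{lem:basic}(1), $h$ and $k$ give uniformly equivalent matrix norms on $A$. Now let $g:(H,\|\cdot\|_k)\to(H,\|\cdot\|_P)$ be the $B$-module isomorphism from Lemma \ref{lem:iso}. For the last assertion, choose $P$ making $A$ self-adjoint and apply \cite{Haa83}.
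\end{proof}

Because the bound is uniform, every system has a largest good summand.

\begin{prop}\label{prop:criterion}
Let $(A,B,H)$ be a system.
\begin{enumerate}
\item Let $\pi$ be a unital completely bounded homomorphism of $A$ into a C*-algebra $N$. If there is a unital completely bounded $E:N\to A$ that is a left, or a right, $A$-module map, then the system is good.
\item Let $N$ be a von Neumann algebra on $X$, and let $u:A\to N$ and $u':B\to N'$ be completely bounded linear maps. Suppose that $V:H\to X$ is nonzero and bounded, with $u(x)V=Vx$ and $u'(b)V=Vb$. Then the system has a nonzero good summand. If $V$ is injective, the system is good.
\end{enumerate}
\end{prop}
\begin{proof}
(1) By taking adjoints, assume that $E$ is a left module map. Identify $A$ with $\pi(A)$. Since $A$ is a quotient of $A^{**}$, we may pass to biduals, using Lemma \ref{lem:modules}. So assume that $A\subseteq N\subseteq\mathrm B(H)$, that $N$ is a von Neumann algebra, and that $E(y)=W(y\otimes1)V$. Replace $W$ by its product with the projection onto $\ol{NVH}$. Then $W$ is an $A$-module map and $WV=1$.

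Apply Lemma \ref{lem:flat} with $P=1$. Then $h\in N$ and $k=h\otimes1$, so $x^\dagger\in N$ for $x\in A$. For $\mu\in A\nu$ and any $\zeta$,
\[
\langle xW\mu,\zeta\rangle=\langle Wx\mu,WV\zeta\rangle=t\langle\mu,x^\dagger V\zeta\rangle=\langle W\mu,E(x^\dagger)\zeta\rangle.
\]
The direct sum $\rho$ of the representations on the spaces $\ol{AW\nu}$ therefore satisfies $\rho(x)^*=\rho(E(x^\dagger))$. It is injective, so by Lemma \ref{lem:basic}(1) it is a complete isomorphism onto a C*-algebra.

(2) Cut $X$ down by the commuting projections onto $\ol{N'VH}$ and $\ol{NVH}$. Then $u$ and $u'$ become unital homomorphisms into commuting von Neumann algebras. By Lemma \ref{lem:basic}(2), $V$ is bounded below on a nonzero summand. Restrict to this summand and cut down again. By Lemma \ref{lem:modules}, $V$ has a left inverse $W$ that is a $B$-module map. Then $E(y)=WyV$ maps $N$ into $B'=A$, and (1) applies. If $V$ is injective, apply this to the complement of the largest good summand.
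\end{proof}

\section{The Weyl inequality}\label{sec:weyl}

Let $(A,B,H)$ be a $K$-system and $\phi$ a normal functional on $A$. A $B$-submodule $Y=eH$, where $e\in A$ is idempotent, is \emph{$\phi$-invariant} if $\phi(eA(1-e))=0$. We then put $\phi(Y)=\phi(e)$. Neither notion depends on the choice of $e$. For $A=\mathrm B(H)$, these are the invariant subspaces of a trace class operator and the traces of its restrictions.

If $Y_1\subseteq Y_2$ are $\phi$-invariant with idempotents $e_1,e_2$, then $p=(1-e_1)e_2$ is an idempotent representing $Y_2/Y_1$. The $\phi$-invariant subspaces $Y$ between $Y_1$ and $Y_2$ correspond to the invariant subspaces $pY$ of $\phi|_{pAp}$, and $\phi(pY)=\phi(Y)-\phi(Y_1)$. Define
\[
s(\phi)=\sup\sum_{j=1}^N|\phi(Y_j)-\phi(Y_{j-1})|,
\]
where $0=Y_0\subseteq\dots\subseteq Y_N=H$ runs over finite $\phi$-invariant nests. The following proof borrows the idea of a Harder--Narasimhan filtration \cite{HN75}.

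\begin{thm}\label{thm:weyl}
For every normal functional $\phi$ on $A$, $s(\phi)\le4K\|\phi\|$.
\end{thm}
\begin{proof}
By the description of one-sided ideals in Section \ref{sec:structure}, the $\phi$-invariant subspaces form a complete lattice, and $\phi$ is continuous along monotone nets in it.

Suppose that $p,q\in A$ are idempotents and that $x\in qAp$ satisfies $\phi(xy)=\phi(yx)$ for all $y\in pAq$. Call $x$ an intertwiner. Taking cluster points of $y_tx$ and $xy_t$, for quasi-inverses $y_t$ of $x:pH\to qH$, shows that $pH\cap\ker x$ and $\ol{xH}$ are invariant for $\phi|_{pAp}$ and $\phi|_{qAq}$, and that
\begin{equation}\label{eq:rank}
\phi(p)=\phi(pH\cap\ker x)+\phi(\ol{xH}).
\end{equation}
If $Y=eH$ and $Y'=e'H$ are $\phi$-invariant, then $(1-e')e$ is an intertwiner for $p=e$ and $q=1-e'$. This gives
\begin{equation}\label{eq:modular}
\phi(Y\vee Y')+\phi(Y\wedge Y')=\phi(Y)+\phi(Y').
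\end{equation}
Put $f=\re\phi$. As in the Hahn decomposition of a measure, \eqref{eq:modular} and monotone continuity imply that $f$ attains its maximum on every interval of the lattice, at a largest element.

Assume that $\|\phi\|<1$, and fix a nest with increments $z_1,\dots,z_N$. Consider all $K$-systems equipped with a functional $\omega_{\alpha,\beta}$, where $\alpha$ and $\beta$ are sequences of norm at most $1$, and an invariant nest with these same increments. Let $m\ge-K$ be the infimum of $f$ over all invariant subspaces in all these systems. The class is closed under ultraproducts. So we may assume that $f(Y_-)=m$ for an invariant subspace $Y_-$ of the given system. We claim that
\begin{equation}\label{eq:swap}
f(X_1)+f(X_2)-f(Y)\ge m\quad\text{for invariant }X_1\subseteq Y\subseteq X_2.
\end{equation}

We may take $Y$ to be the largest maximizer of $f$ in the interval. Choose commuting idempotents onto $X_1,Y,X_2$, and let $p$ and $q$ be their successive differences. By \eqref{eq:rank}, an intertwiner $x\in qAp$ gives invariant subspaces $X_1\subseteq Y'\subseteq Y\subseteq Y''\subseteq X_2$ with $f(Y'')-f(Y)=f(Y)-f(Y')\ge0$. Thus $Y''=Y$ and $x=0$.

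By the Hahn--Banach theorem, there is therefore $y\in pAq$ such that $x\mapsto\phi(x+yx-xy)$ has arbitrarily small norm on $qAp$. Let $\chi$ be the composition of this functional with $x\mapsto qxp$. Conjugation by $1+y$ fixes $\chi$, and shows that $X_1+(1+y)qH$ is invariant for $\phi-\chi$, with value $\phi(X_1)+\phi(q)$. This subspace has an idempotent of norm at most $K$, however large $y$ is. In an ultrapower we obtain a $\phi$-invariant subspace with that value, which proves \eqref{eq:swap}.

Taking $X_2=Y_-$ shows that $f$ is decreasing below $Y_-$. Taking $X_1=Y_-$ shows that it is increasing above $Y_-$. By \eqref{eq:modular},
\[
\re z_j\ge f(Y_j\wedge Y_-)-f(Y_{j-1}\wedge Y_-).
\]
The right sides are nonpositive and sum to $m$. So the negative parts of the $\re z_j$ sum to at most $K$. Apply this to $\pm\phi$ and $\pm i\phi$.
\end{proof}

\begin{cor}\label{cor:row}
Let $(Y_j)$ be a finite nest of $B$-submodules, with idempotents $e_j$ of norm at most $K$. Put $p_j=(1-e_{j-1})e_j$ and $\mathcal T=\{x\in A\mid xY_j\subseteq Y_{j-1}\text{ for all }j\}$. There are $r_j,c_j\in p_j+\mathcal T$ with $r_j=r_jp_j$ and $c_j=p_jc_j$, such that the row $(r_j)$ and the column $(c_j)$ have norm at most $C$.
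\end{cor}
\begin{proof}
The nest is invariant for every normal functional annihilating $\mathcal T$. By Theorem \ref{thm:weyl} and duality, for each choice of signs there is $u_\epsilon\in\sum\epsilon_jp_j+\mathcal T$ of norm at most $4K$. Let $s_j$ be the average of $\epsilon_ju_\epsilon$. By Bessel's inequality, $(s_j)$ has row and column norm at most $4K$. Take $r_j=s_jp_j$ and $c_j=p_js_j$.
\end{proof}

\section{The similarity of algebras with a trace}\label{sec:trace}

Here a trace is a linear functional with $\tau(xy)=\tau(yx)$. No positivity is assumed.

\begin{prop}\label{prop:trace}
If $A$ has a nonzero normal trace $\tau$, then the system $(A,B,H)$ has a nonzero good summand.
\end{prop}

Write $\tau=\omega_{\xi,\eta}$ on $H^\infty$. Replace $H$ by the quotient of $\ol{A\xi}$ by the vectors annihilated by $\eta A$. This replaces $A$ by a summand, and makes $\xi$ and $\eta$ cyclic for $A$. We use the normalized trace on $M_n(A)$ and the normalized Hilbert--Schmidt norm on $M_n(H)$. Writing $g\tau=\tau(\,\cdot\,g)$ and $g\xi=(g_{ij}\xi)$, we have $\|gg'\tau\|\le\|g\xi\|\|\eta g'\|$.

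Let $\Gamma_n$ be the commutator subgroup of $GL_n(A)$. It contains the elementary matrices. For $g\in GL_n(A)$, put
\[
\ell(g)=\inf\Bigl\{\sum\|x_i\tau\|\Bigm|g\in\Gamma_ne^{x_1}\cdots e^{x_m},\ x_i\in A\Bigr\}\in[0,\infty].
\]
The next lemma plays the part of an inequality for the determinant of \cite{HS84}.

\begin{lem}\label{lem:det}
There are $c,\Lambda>0$ such that $\|g\tau\|\ge ce^{-\Lambda\ell(g)}$ for all $n$ and all $g\in GL_n(A)$.
\end{lem}
\begin{proof}
Let $\mathcal W$ consist of those $w\in M_k(A)$, $k\ge1$, that preserve a nest in $H^k$ having $k$ quotients isomorphic to $H$, and act on the quotients by unimodular scalars $\lambda_j$. For such $w$, Corollary \ref{cor:row} and Lemma \ref{lem:iso} give $r,r'\in M_k(A)$ of norm at most $C$ such that $r$ maps the coordinate nest into this nest, $r'$ maps this nest into the coordinate nest, and the induced maps on quotients are mutually inverse. With $\lambda=\mathrm{diag}(\lambda_j)$, we get $\tau(r\lambda^{-1}xr'w)=\tau(x)$ for $x\in A$. Hence
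\[
\mu=\inf\{\|w\tau\|\mid w\in\mathcal W\}>0.
\]

Suppose that $\ell(g)<\infty$ and $\|g\tau\|<1$. Replace $g$ by $g\oplus g$ and use Whitehead's lemma to write commutators as products of elementary matrices. After subdividing the factors, we can write $g^{-1}=\prod_{i=1}^N(1+Z_i)$ with $N$ arbitrarily large, where the $Z_i$ are of two kinds. Those of the first kind have one nonzero entry, off the diagonal, and satisfy $\sum\|Z_i\|^2\le1$. The others satisfy $\sum\|Z_i\tau\|\le\ell(g)+1$. Let $\theta=\|g\tau\|^{1/N}$. The cyclic block matrix $G$ with weights $\theta(1+Z_1),\dots,\theta(1+Z_N),\theta^{-N}g$ is similar to a scalar permutation matrix, since the weights have product $1$.

Given $w\in\mathcal W$, replace these weights by
\[
\theta\bigl(1+r(Z_i\otimes1)r'\bigr)(1\otimes w),\qquad\theta\bigl(1\otimes w+r(Z_i\otimes\lambda)r'\bigr),\qquad\theta^{-N}r(g\otimes\lambda)r'
\]
for the first kind, the second kind and the last weight respectively. The new cyclic matrix acts on the $j$th quotient as $\lambda_jG$, so it belongs to $\mathcal W$. If $w\tau=\omega_{\alpha,\beta}$, then $r(Z_i\otimes1)r'(1\otimes\alpha)$ is orthogonal to $1\otimes\alpha$ for $Z_i$ of the first kind. So the functionals of the three types of weight have norms at most
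\[
\theta\|w\tau\|(1+C\|Z_i\|^2),\qquad\theta\|w\tau\|+C\|Z_i\tau\|,\qquad C.
\]
It follows that $(N+1)\mu\le\theta N\mu+C(1+\ell(g))$. Letting $N\to\infty$ gives $-\mu\log\|g\tau\|\le C(1+\ell(g))$.
\end{proof}

\begin{lem}\label{lem:tracial}
There is a C*-algebra $N$, generated by a completely isomorphic copy of $A$, with a tracial state $\psi$ whose restriction to $A$ is normal.
\end{lem}
\begin{proof}
\emph{Step 1: an extremal inner product.} Let $\mathcal P$ be the cone of equivalent inner products on $H$ for which $B$ acts completely contractively. For $P\in\mathcal P$, using the dual norm on $H^*$, put
\[
m(P)=\inf\bigl\{\|g\xi\|_P\|\eta g'\|_P\,e^{\Lambda\ell(gg')}\bigm|n\ge1,\ g,g'\in GL_n(A)\bigr\}.
\]
This is positive by Lemma \ref{lem:det}, and $m(a^*Pa)=m(P)$ for invertible $a\in A$. By Lemma \ref{lem:iso}, $m$ is bounded, and we can choose $C^{-1}\le P_\delta\le C$ with $(1+\delta^2)m(P_\delta)\ge\sup m$. Let $N$ be the C*-algebra generated by $A$ in the ultraproduct of the algebras $\mathrm B(H,P_\delta)$ as $\delta\to0$. From now on, adjoints are taken in $N$.

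A family $(g_\delta,g'_\delta)$ that attains $m(P_\delta)$ up to a factor $1+o(1)$ gives two states $\psi_1,\psi_2$ on $N$. They are the limits of the vector states of $g_\delta\xi$ and of the vector representing $\eta g'_\delta$. Replacing $g_\delta$ by $e^{tx}g_\delta$ shows that
\begin{equation}\label{eq:normal}
|\psi_1(x)|\le\Lambda\|x\tau\|,\quad x\in A.
\end{equation}

Let the \emph{admissible} matrices be the smallest class of square matrices over $N$ that contains $1\in M_1(N)$, is closed under left multiplication by the groups $\Gamma_k$, and contains every block upper triangular matrix with admissible diagonal blocks. Let $M\in M_k(N)$ be admissible, and choose representatives $M_\delta$ of the same form. By induction and the cyclicity of $\xi$, the vector $M_\delta(1_k\otimes g\xi)$ is a limit of vectors $h\xi$ with $h\in\Gamma_{kn}(1_k\otimes g)$. The analogous statement holds for $(1_k\otimes\eta g')M_\delta^{-1}$. Therefore
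\begin{equation}\label{eq:admissible}
\Tr\psi_1(M^*M)\ge k,\qquad\Tr\psi_2((M^*M)^{-1})\ge k,
\end{equation}
where $\Tr$ is the unnormalized trace.

For $g\in\Gamma_k$, orthogonalizing the columns in order gives an admissible matrix $M=gU$, with $U$ upper unitriangular and $M^*M=\mathrm{diag}(D_1,\dots,D_k)$. Call the $D_j$ \emph{pivots}. A pivot describes the inner product of a subquotient of the $B$-module $(H,P_\delta)^k$. Hence, if $T$ is a positive combination of pivots, then $P_\delta(1+\delta T_\delta)\in\mathcal P$. A pair that attains the infimum for this inner product up to a factor $1+\delta^2$ is almost minimizing for $P_\delta$. By the choice of $P_\delta$, the resulting states satisfy $\psi_1(T)\le\psi_2(T)$.

By the minimax theorem, some pair $(\psi_1,\psi_2)$ in the closed convex hull of the pairs above satisfies $\psi_1(D)\le\psi_2(D)$ for every pivot $D$. It still satisfies \eqref{eq:normal} and \eqref{eq:admissible}.

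\emph{Step 2: the two states agree.} We can \emph{split} a column $v$ of $M=gU$ with pivot $D$ as follows. Insert a new coordinate $e$ immediately after it, rotate the two columns through $\pi/4$, and orthogonalize. The result is again of the form $gU$. The new columns and pivots are
\begin{equation}\label{eq:split}
\frac{v+e}{\sqrt2},\quad\frac{eD-v}{\sqrt2}\cdot\frac2{1+D}\qquad\text{and}\qquad\frac{1+D}2,\quad\frac{2D}{1+D}.
\end{equation}
The logarithms of the new pivots are increasing functions of $D$ with sum $\log D$. Each is at most a fixed fraction of $\log D$ in absolute value. So after $n$ rounds of splitting every column, the descendants $D_l$ of $D$ satisfy
\[
\sum_l\|D_l-1\|^2\to0,\qquad\sum_l(D_l-1)\to\log D\qquad(n\to\infty).
\]
By \eqref{eq:admissible}, summing over all pivots,
\[
\sum(\psi_2-\psi_1)(D_l)\le\sum\psi_2(D_l+D_l^{-1}-2)\to0.
\]
Each term on the left is nonnegative. Hence $\psi_1(\log D)=\psi_2(\log D)$ for every pivot $D$.

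For a column $a$ and a matrix $X$ over $A$, put $x=(X,ta)$. Then $1+t^2a^*(1+XX^*)^{-1}a$ is a pivot of $\left(\begin{smallmatrix}1&0\\x&1\end{smallmatrix}\right)$. Expanding and polarizing, we see that the states agree on all elements $a^*(XX^*)^nb$. With $X$ bidiagonal, these include all words in $A$ and $A^*$. So $\psi_1=\psi_2=:\psi$, and $\psi|_A$ is normal by \eqref{eq:normal}.

\emph{Step 3: $\psi$ is a trace.} For admissible $M\in M_k(N)$, put
\[
\varphi_M(Y)=\Tr\psi(M^*YM),\qquad\rho(M)^2=\Tr\psi\bigl(|M-(M^*)^{-1}|^2\bigr).
\]
Let $J$ be the set of $y\in N$ such that $\varphi_M(ye_{ij})\to0$ as $\rho(M)\to0$, uniformly in $k$, $M$ and $i\ne j$. By \eqref{eq:admissible}, the positive scalar matrix $(\varphi_M(e_{ij}))$ has trace at most $k+\rho(M)^2$. It has determinant at least $1$, since $SL_k(\mathbb C)\subseteq\Gamma_k$. So it tends to the identity in norm as $\rho(M)\to0$. In particular $1\in J$, and the numbers $\varphi_M(e_{jj})$ stay bounded.

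Let $x\in A$ and $X=txe_{jj}\in M_k(A)$. Orthogonalize the two block columns of $\left(\begin{smallmatrix}1&0\\X&1\end{smallmatrix}\right)$, obtaining $\binom1X$ and $\binom{-X^*}1(1+XX^*)^{-1}$. Perform $n$ rounds of splitting in blocks, and call the result $V$. Its block pivots $D_l$ differ from $1$ only in position $(j,j)$. The matrix $M'=V(1\otimes M)$ is admissible, and
\[
\rho(M')^2\le C\Bigl(2^n\rho(M)^2+\sum\|D_l-1\|^2\Bigr).
\]
By \eqref{eq:split}, the first two block entries of each column of $V$ are those of an original column multiplied by $\pm2^{-n/2}(1+O(t^2))$, uniformly in $n$. Hence, for $Y=ye_{ij}$,
\begin{align*}
\varphi_{M'}(e_{12}\otimes Y)&=\varphi_M(YX-XY)+O(t^2),\\
\varphi_{M'}(e_{21}\otimes Y)&=\varphi_M(X^*Y-YX^*)+O(t^2).
\end{align*}
Suppose that $y\in J$. Choose $t$ small, then $n$ large, and then $\rho(M)$ small. For $i\ne j$ we conclude that $yx$ and $yx^*$ belong to $J$. Thus $J$ contains every word. Taking $M=1$ and $k=i=j=1$ gives $\psi(yx-xy)=\psi(x^*y-yx^*)=0$ for every word $y$.
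\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:trace}]
Let $N_1$ be the finite von Neumann algebra given by the GNS representation of $\psi$, and let $A_1$ be the weak-* closure of the image of $A$. Let $H_1$ be the closure of $A_1$ in $L^2(N_1)$, and let $B_1$ be the algebra of right multiplications by $A_1$ on $H_1$. By Lemmas \ref{lem:modules} and \ref{lem:basic}(1), $(B_1',B_1,H_1)$ is a system.

We claim that $B_1'=A_1$. For $T\in B_1'$, choose columns $x_n$ over $A_1$ within $n^{-2}$ of $(1,T1)$ in $H_1^2$, and quasi-inverses $y_n$ at level $1/n$. A cluster point of $x_ny_n$ is an idempotent in $M_2(A_1)$ onto the graph of $T$, of norm at most $C$. So $T\in A_1$, as in Lemma \ref{lem:symmetry}.

Proposition \ref{prop:criterion}(2), applied to $H_1\subseteq L^2(N_1)$, shows that $A_1$ is good. Both $A$ and $A_1$ are summands of $A^{**}$, and the nonzero functional $\psi|_A$ is carried by both. So they have a nonzero summand in common.
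\end{proof}

\section{The similarity of algebras with a modular flow}\label{sec:flow}

We now imitate the construction of the continuous core \cite{Tak73}. The new difficulty is that the flow need not be uniformly bounded. By a \emph{smoothing} of $x$ we mean $\int k(t)\sigma_t(x)\,dt$ with $k$ a Gaussian.

\begin{prop}\label{prop:flow}
Let $(A,B,H)$ be a system, and let $(U_t)$ be a strongly continuous one-parameter group of bounded operators with $\sigma_t=\Ad U_t$ preserving $A$. Let $\psi=\omega_{\xi,\eta}$ be $\sigma$-invariant. Suppose that $\psi(xA)=0$ implies $x=0$, and that
\[
\psi(xy)=\psi(y\sigma_{-i}(x))
\]
for all smoothings $x$ and $y$. Then the system is good.
\end{prop}
\begin{proof}
The identity extends to all $y\in A$. If $x$ is a smoothing of a central idempotent, it shows that the entire function $w\mapsto\sigma_w(x)$ has period $i$. This function is bounded on horizontal strips, so it is constant. Hence $\sigma$ fixes the central idempotents, and it suffices to find one nonzero good summand. Assume that the central idempotents are self-adjoint, and let $\mathcal Z$ be their weak-* closed real span.

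\emph{Step 1: a bounded flow.} Call a family of invertible operators tame if it is bounded together with its inverses. By Proposition \ref{prop:uniform} with $P=U_n^*U_n$, there are invertible $g_n\in A$, $n\in\mathbb Z$, such that the automorphisms $\beta_n=\Ad g_n\circ\sigma_n$ and their inverses are uniformly completely bounded. Put
\[
\gamma(r,s)=g_r\sigma_r(g_s)g_{r+s}^{-1}.
\]
Then $\Ad\gamma(r,s)=\beta_r\beta_s\beta_{r+s}^{-1}$. By Lemma \ref{lem:basic}(2) and exhaustion, there are $z(r,s)\in\mathcal Z$ such that $e^{-z(r,s)}\gamma(r,s)$ is tame. The identity $\gamma(r,s)\gamma(r+s,t)=\beta_r(\gamma(s,t))\gamma(r,s+t)$ gives
\begin{equation}\label{eq:cocycle}
z(r,s)+z(r+s,t)=z(s,t)+z(r,s+t)+O(1).
\end{equation}
An invariant mean on $\mathbb Z$ corrects $z$ by a bounded amount to a $2$-cocycle, and $H^2(\mathbb Z,\mathcal Z)=0$. So after multiplying the $g_n$ by central elements, we may assume that $\gamma$ is tame on $\mathbb Z^2$ and that $g_0=1$.

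For $0\le r<1$, put $g_{n+r}=\sigma_r(g_n)$. The automorphisms $\beta_s^{\pm1}$, $s\in\R$, are uniformly completely bounded, so $z$ and \eqref{eq:cocycle} extend to $\R$. Direct computation shows that $\gamma(r,s)$ is tame for $0\le r<1$ and $s\in\R$. By \eqref{eq:cocycle}, $z(r+s,t)=z(s,t)+O(1)$ for such $r$. Hence $z(r,n)=O(1)$ for all $r\in\R$ and $n\in\mathbb Z$. Using \eqref{eq:cocycle} again, we get $z(r,\{2s\})=2z(r,s)+O(1)$ for $0\le s<1$, where $\{2s\}$ is the fractional part. The supremum of $\|z(r,s)\|$ over $0\le s<1$ is finite for each $r$, so it is $O(1)$. Thus $\gamma$ is tame on $\R^2$. In particular, $\|g_s^{\pm1}\|$ grows at most exponentially.

On $L^2(\R,H)$, define the group
\[
(\tilde U_rF)(s)=g_sU_rg_{s-r}^{-1}F(s-r)=\gamma(r,s-r)^{-1}g_rU_rF(s-r).
\]
The second formula shows that $\Ad\tilde U_r$ is uniformly completely bounded on $A\bo\mathrm B(L^2(\R))$. Let $\mathcal C$ be its fixed point algebra. Averaging quasi-inverses with an invariant mean and applying Lemma \ref{lem:modules}, we see that $\mathcal C$ and $\mathcal C'$ form a system.

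\emph{Step 2: generators.} The algebra $\mathcal C$ contains the multiplication operators $\hat x(s)=\beta_s(x)$ for $x\in A$. It also contains the strongly continuous group
\[
(\Lambda_tF)(s)=g_sg_{s+t}^{-1}F(s+t)=\beta_s(g_t)^{-1}\gamma(s,t)F(s+t),
\]
and $\Lambda_t\hat x\Lambda_{-t}=\widehat{\sigma_t(x)}$. The automorphisms $\theta_q=\Ad e^{iqs}$ preserve $\mathcal C$, and satisfy $\theta_q(\Lambda_t)=e^{-iqt}\Lambda_t$. Their fixed point algebra is $\hat A$. An invariant mean gives a completely bounded $\hat A$-bimodule projection of $\mathcal C$ onto $\hat A$.

Let $a=\int k(t)\Lambda_t\,dt$ with $k$ a Gaussian. By Plancherel's theorem, $\int\theta_q(a)^*\theta_q(a)\,dq$ and $\int\theta_q(a)\theta_q(a)^*\,dq$ are bounded. So for $y\in\mathcal C$, the function $q\mapsto\theta_q(aya)$ is weak-* integrable, and $\int e^{iqt}\theta_q(aya)\,dq\in\hat A\Lambda_t$. By uniqueness of Fourier transforms, a normal functional annihilating every $\hat A\Lambda_t$ annihilates $aya$. Letting $k$ approach a point mass shows, as in \cite{Lan79}, that the $\hat x\Lambda_t$ span a weak-* dense subspace of $\mathcal C$.

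\emph{Step 3: a trace.} Now take $k(t)=e^{-t^2}$. A multiple $\omega$ of the functional given by the vector $e^{-2(s+i)^2}g_s\xi$ and the covector $e^{-2s^2}\eta g_s^{-1}$ satisfies $\omega(\hat x\Lambda_t)=\psi(x)k(t+i)$. Hence
\[
\omega(\hat x\Lambda_s\,a\,\hat y\Lambda_t)=\int k(r-s)k(r+t+i)\psi(x\sigma_r(y))\,dr.
\]
For smoothings $x$ and $y$, the substitution $r\mapsto-i-r$ and a shift of contour show that this is symmetric in $(x,s)$ and $(y,t)$. By density,
\begin{equation}\label{eq:omega}
\omega(uav)=\omega(vau),\quad u,v\in\mathcal C.
\end{equation}

Consider the idempotents $e\in\mathcal C$ with $e=wae$ for some $w\in e\mathcal C$. By \eqref{eq:omega}, $\tau_e(u)=\omega(uw)$ is a normal trace on $e\mathcal Ce$, and $\omega(uev)=\tau_e(evaue)$ for $u,v\in\mathcal C$. By Lemma \ref{lem:cut}(2), the weak-* closed ideal generated by these idempotents contains $a$. Since $\omega(\hat xa)\ne0$ when $\psi(x)\ne0$, some $\tau_e$ is nonzero.

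By Proposition \ref{prop:trace}, the largest good summand of $\mathcal C$ is nonzero. It is $\theta$-invariant, so it is $\hat z\mathcal C$ for a central idempotent $z\in A$. Proposition \ref{prop:criterion}(1), applied to the projection onto $\hat A$, shows that $zA$ is good.
\end{proof}

\section{The existence of positive pairs}\label{sec:positive}

Let $(A,B,H)$ be a system and $\phi=\omega_{\xi,\eta}$. If $Y=eH$ is $\phi$-invariant, then the $A$-submodule $Z=\ol{A(1-e)\xi}$ satisfies
\begin{equation}\label{eq:cut}
\xi\in Y+Z,\qquad\eta(Y\cap Z)=0.
\end{equation}
Conversely, if a $B$-submodule $Y$ and an $A$-submodule $Z$ satisfy \eqref{eq:cut}, then $Y$ is invariant for $\phi|_A$, $Z$ is invariant for $\phi|_B$, and $\phi(Y)+\phi(Z)=\phi(1)$. So the following definition is symmetric in $A$ and $B$. It is also symmetric in $H$ and $H^*$, since a scalar diagonal unitary moves the phases from the covector to the vector.

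\begin{defn}
A pair $(\xi,\eta)\in H\times H^*$ is \emph{$(C,\eps)$-positive} if the following holds. Let $(t_a)$ be nonnegative and finitely supported, let $|\zeta_a|=1$, and let $\alpha\in M(H)$ and $\beta\in M(H)^*$. Put
\[
\Xi=\sum t_a\xi\otimes e_{aa}+\alpha,\qquad\Theta=\sum t_a\zeta_a\eta\otimes e_{aa}+\beta,\qquad\phi=\omega_{\Xi,\Theta}.
\]
Then every $\phi$-invariant $Y\subseteq M(H)$ satisfies
\begin{multline}\label{eq:positive}
|\phi(Y)|+|\phi(1)-\phi(Y)|\\
\le\re\sum_a\bigl(t_a^2(\eta\xi+\eps)+t_a\eta\alpha_{aa}+t_a\bar\zeta_a\beta_{aa}\xi\bigr)+C(\|\alpha\|^2+\|\beta\|^2).
\end{multline}
The pair is \emph{positive} if $\eta\xi=1$ and it is $(C,0)$-positive for some $C$.
\end{defn}

\begin{lem}\label{lem:ultra}
In an ultraproduct of $K$-systems, the limit of bounded $(C,\eps_n)$-positive pairs with $\eps_n\to0$ is $(C,0)$-positive.
\end{lem}
\begin{proof}
Given $\Xi$, $\Theta$ and an idempotent $e$ onto $Y$ in the ultraproduct, put $\alpha_1=e\Xi$, $\alpha_2=(1-e)\Xi$, $\beta_1=\Theta e$ and $\beta_2=\Theta(1-e)$. Then
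\[
\omega_{\alpha_2,\beta_1}=0\text{ on }M(A),\qquad\omega_{\alpha_1,\beta_1}+\omega_{\alpha_2,\beta_2}=\omega_{\Xi,\Theta}\text{ on }M(B).
\]
For representing sequences, these identities hold up to functionals of norm $o(1)$. Make the first exact by appending new columns of norm $o(1)$ to $\alpha_2$ and $\beta_1$. Then make the second exact by appending new rows of norm $o(1)$ to $\Xi$ and $\Theta$. Now $\ol{M(A)\alpha_2}$ is invariant for $\omega_{\Xi,\Theta}|_{M(B)}$, with value $\beta_2\alpha_2$. Apply \eqref{eq:positive} and take the limit.
\end{proof}

\begin{prop}\label{prop:existence}
Let $(A,B,H)$ be a nonzero system. There are an ultrapower $(\mathcal A,\mathcal B,\mathcal H)$ of its amplification, a positive pair $(\xi^+,\eta^+)$ in a corner of this ultrapower, and a bounded $V:H\to\mathcal H$ intertwining $A$ and $B$, such that $\eta^+$ does not annihilate $\mathcal A\mathcal BVH$.
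\end{prop}
\begin{proof}
Fix a unit vector $\xi_0\in H$, and let $R$ be the projection of $M(H)$ onto $\xi_0\otimes\ell^2\otimes\ell^2$. For a small $\theta>0$, to be fixed at the end, put
\[
|\xi|^2=\theta^2\|R\xi\|^2+\|\xi-R\xi\|^2,\qquad\kappa=\sup\frac{s(\omega_{\xi,\eta})}{|\xi|\,\|\eta\|},
\]
the supremum being over $M(H)\times M(H)^*$. By Theorem \ref{thm:weyl}, $1/\theta\le\kappa\le4K/\theta$. Further amplification does not change $\kappa$.

Let $0<\eps<1/2$. Choose $\xi,\eta$ of norm one and an invariant nest $(Y_j)_{j=0}^N$ whose increments $z_j$ satisfy $\sum|z_j|\ge(1-\eps)\kappa|\xi|$. Then
\begin{equation}\label{eq:near}
1-\eps\le\sum|z_j|\le4K,\qquad\|\xi-R\xi\|\le8K\theta.
\end{equation}
Fix a unimodular $\lambda$ of infinite order. By repeating members of the nest, we can arrange that $\bigl|\lambda^jz_j-|z_j|\bigr|\le\eps|z_j|$ for all $j$.

Let $(Z_j)$ be the decreasing nest associated with $(Y_j)$ as in \eqref{eq:cut}, with $Z_0=M(H)$. Apply Corollary \ref{cor:row} to both nests. This gives $p_j,r_j,c_j\in M(A)$ for $Y_j/Y_{j-1}$ and $p'_j,r'_j,c'_j\in M(B)$ for $Z_{j-1}/Z_j$. By \eqref{eq:cut}, the functional induced on $p_jM(A)p_j$ is given by the pair $(p_jp'_j\xi,\eta p_jp'_j)$. In the corner of the next amplification determined by $\bigoplus p_j$ and $\bigoplus p'_j$, define
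\[
\xi^+=\sum_jp_jp'_j\xi\otimes e_{jj},\qquad\eta^+=\sum_j\lambda^j\eta p_jp'_j\otimes e_{jj}.
\]
Up to phases, these are the diagonals of the matrices $(c_ic'_j\xi)$ and $(\eta r_ir'_j)$. So their norms are at most $C(K)$, and
\begin{equation}\label{eq:overlap}
\eta^+\bigl((c_ic'_j\xi)_{ij}\bigr)=\eta^+\xi^+=\kappa|\xi|+O(\eps).
\end{equation}

We show that $(\xi^+,\eta^+)$ is $(C,C\eps)$-positive, with $C$ depending only on $K$ and $\theta$. Form $\Xi$ and $\Theta$ from this pair and data $t_a,\zeta_a,\alpha,\beta$. Write $\alpha^{ij}$ and $\beta^{ij}$ for the components of $\alpha$ and $\beta$ belonging to $p_ip'_j$. Put $T=\mathrm{diag}(t_a)$ and $U=\mathrm{diag}(\zeta_a)$. For $L>N$, amplify once more and set
\begin{align*}
\tilde\Xi&=\sum_{m=1}^L\xi\otimes T\otimes e_{mm}+\sum_{l=N+1}^L\sum_{i,j}r_ir'_j\alpha^{ij}\otimes e_{l-i,l-j},\\
\tilde\Theta&=\sum_{m=1}^L\lambda^{-m}\eta\otimes TU\otimes e_{mm}+\sum_{l=N+1}^L\sum_{i,j}\lambda^{-l}\beta^{ij}c_ic'_j\otimes e_{l-i,l-j}.
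\end{align*}
By the row and column bounds, the second sums have norms at most $C\sqrt L\|\alpha\|$ and $C\sqrt L\|\beta\|$.

Extend the nests constantly to all integer indices. The subspaces $\bigoplus_mY_{l-m}$ and $\bigoplus_mZ_{l-m}$, with $m$ the row index and the column index respectively, satisfy \eqref{eq:cut} for $(\tilde\Xi,\tilde\Theta)$. For $N<l\le L$, the pair induced on the $l$th quotient is $(\Xi,\lambda^{-l}\Theta)$. Therefore
\[
(L-N)\,s(\omega_{\Xi,\Theta})\le\kappa|\tilde\Xi|\,\|\tilde\Theta\|\le\frac{\kappa|\xi|}2\Bigl(\frac{|\tilde\Xi|^2}{|\xi|^2}+\|\tilde\Theta\|^2\Bigr).
\]
Expand the squares, divide by $L$ and let $L\to\infty$. We get
\[
s(\omega_{\Xi,\Theta})\le\re\sum_a\bigl(\kappa|\xi|t_a^2+t_a\ell_1(\alpha_{aa})+t_a\bar\zeta_a\ell_2(\beta_{aa})\bigr)+C(\|\alpha\|^2+\|\beta\|^2),
\]
where $\ell_1$ and $\ell_2$ are bounded linear functionals independent of the data. Take $T=e_{11}$ and $U=1$, and use $s(\phi)\ge\re\phi(1)$. This shows that $\|\ell_1-\eta^+\|$ and $\|\ell_2-\xi^+\|$ are at most $C\sqrt\eps$. Together with \eqref{eq:overlap}, this proves the claim.

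Now let $\eps\to0$ along an ultrafilter, identifying repeated amplifications with $M(H)$. By Lemma \ref{lem:ultra}, the limit pair is positive after normalization. The limit of $R\xi$ has the form $\xi_0\otimes\nu$, with $\nu$ in the ultrapower of $\ell^2\otimes\ell^2$. Put $V\zeta=\zeta\otimes\nu$. If $\theta$ is small in terms of $K$, then \eqref{eq:near} and \eqref{eq:overlap} show that $\eta^+((c_ic'_jR\xi)_{ij})$ stays away from zero.
\end{proof}

\begin{lem}\label{lem:faithful}
Let $(\xi,\eta)$ be a positive pair and $\psi=\omega_{\xi,\eta}$.
\begin{enumerate}
\item Suppose that $f\in A$ satisfies $\psi(fA(1-f))=0$. Then $0\le\psi(f)\le1$. If $\psi(f)=0$, then $\xi\in\ol{A(1-f)\xi}$. If $\psi(f)=1$, then $\eta\in\ol{\eta fA}$.
\item The pair induces a positive pair in a corner in which both $\xi$ and $\eta$ are cyclic for both algebras. Passing to this corner preserves the values of $\psi$ on central idempotents.
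\end{enumerate}
\end{lem}
\begin{proof}
(1) Let $e'\in B$ be an idempotent onto $\ol{A(1-f)\xi}$. Then $\eta fe'=0$ and $(1-e')(1-f)\xi=0$. So $e'H$ is invariant for $\psi|_B$, with value $1-\psi(f)$, and \eqref{eq:positive} gives $|\psi(f)|+|1-\psi(f)|\le1$. The subspace remains invariant when $\eta$ is replaced by $\eta+\beta(1-e')$. If $\psi(f)=0$, it follows that
\[
|\beta(1-e')\xi|\le\re\beta(1-e')\xi+C\|\beta\|^2,\quad\beta\in H^*.
\]
Hence $(1-e')\xi=0$. The last assertion is dual.

(2) Inequality \eqref{eq:positive} persists on restriction to a $B$-submodule containing $\xi$, since an invariant subspace for the restricted functional is invariant for the original one. By symmetry, it persists on restriction to an $A$-submodule containing $\xi$, and on passage to the quotient by a submodule annihilated by $\eta$.

First restrict to $\ol{B\xi}\cap\ol{A\xi}$, so that $\xi$ is cyclic for both algebras. Next divide by the annihilator $eH$ of $\eta B$. By (1), $(1-e)\xi$ is cyclic for $A$, so the image of $\xi$ is still cyclic for both algebras. Finally, divide by the annihilator of $\eta A$ in the same way.
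\end{proof}

\section{The modular flow of a positive pair}\label{sec:tomita}

Throughout this section, $(\xi,\eta)$ is a positive pair in a system $(A,B,H)$, both $\xi$ and $\eta$ are cyclic for both algebras, and $\psi=\omega_{\xi,\eta}$. We follow the outline of the resolvent proof of Tomita's theorem \cite{vD74}, with \eqref{eq:positive} in place of self-adjointness.

Let $G$ and $G'$ be the closures in $H\oplus H^*$ of $\{(x\xi,\eta x)\mid x\in A\}$ and $\{(b\xi,\eta b)\mid b\in B\}$. Then
\begin{equation}\label{eq:G}
G=\{(v,w)\mid wb\xi=\eta bv\text{ for all }b\in B\},
\end{equation}
and symmetrically for $G'$. One inclusion is clear. For the other, let $(v,w)$ belong to the right side, and let $e\in M_2(A)$ be an idempotent of norm at most $K$ onto $\ol{B(t\xi,v)}$. Then $(-w,t\eta)e=0$, so $x=te_{21}$ satisfies $x\xi=(1-e_{22})v$ and $\eta x=we_{11}$. As $t\to\infty$, we have $\eta e_{22}\to0$ and $(1-e_{11})\xi\to0$. By cyclicity, $e_{22}\to0$ and $e_{11}\to1$ weakly, so $(v,w)\in G$.

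By \eqref{eq:G} and cyclicity, $G$ and $G'$ are graphs of injective operators. So we can define an injective operator $\Delta$ on $H$ by
\[
\Delta v=v'\quad\text{if }(v,w)\in G\text{ and }(v',w)\in G'\text{ for some }w.
\]
It fixes $\xi$, and its transpose fixes $\eta$.

\begin{lem}\label{lem:sectorial}
For $\lambda\notin[0,\infty)$, the operator $\lambda-\Delta$ is invertible, and $\|(\lambda-\Delta)^{-1}\|\le C/\bigl|\lambda-|\lambda|\bigr|$.
\end{lem}
\begin{proof}
Let $t>0$, $|\zeta|=1$, $\alpha\in H$ and $\beta\in H^*$. The pair
$\left(\begin{smallmatrix}\xi&\alpha\\0&t\xi\end{smallmatrix}\right)$,
$\left(\begin{smallmatrix}\eta&0\\\beta&t\zeta\eta\end{smallmatrix}\right)$,
paired entrywise, has the first row as an invariant subspace, with increments $1$ and $t^2\zeta$. Add $x\in A$ times the first row of the vector to the second, and subtract $b\in B$ times the second column from the first. Apply the inverse operations to the covector. The increments are unchanged, and up to terms of third order in $(\alpha,\beta,x,b)$ the pair becomes
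\[
\begin{pmatrix}\xi-b\alpha&\alpha\\x\xi-tb\xi&t\xi+x\alpha\end{pmatrix},\qquad
\begin{pmatrix}\eta-\beta x&\eta b-t\zeta\eta x\\\beta&t\zeta\eta+\beta b\end{pmatrix}.
\]
The terms of second order in \eqref{eq:positive} give
\begin{multline*}
0\le\re\bigl((t\eta x-\eta b)\alpha+\beta(t\bar\zeta b\xi-x\xi)\bigr)\\
+C\bigl(\|\alpha\|^2+\|\beta\|^2+\|x\xi-tb\xi\|^2+\|\eta b-t\zeta\eta x\|^2\bigr).
\end{multline*}
Minimizing over $\alpha$ and $\beta$ and using the triangle inequality,
\[
|1-\zeta|\bigl(\|x\xi\|+t\|\eta x\|\bigr)\le C\bigl(\|x\xi-tb\xi\|+\|\eta b-t\zeta\eta x\|\bigr).
\]
Put $\lambda=\bar\zeta t^{-2}$ and replace $(x,b)$ by $(\lambda x,b/t)$. For $(v,w)\in G$ and $(v',w')\in G'$, we get
\[
\bigl|\lambda-|\lambda|\bigr|\bigl(\|v\|+t\|w\|\bigr)\le C\bigl(\|\lambda v-v'\|+t^{-1}\|w-w'\|\bigr).
\]
So the map $G\oplus G'\to H\oplus H^*$ with value $(\lambda v-v',w-w')$ is bounded below. If $(\theta,\nu)$ annihilates its range, then $(\nu,-\theta)\in G$ and $(\nu/\lambda,-\theta)\in G'$ by \eqref{eq:G}. The inequality for $1/\lambda$ then gives $\nu=\theta=0$. Thus the map is onto, and the lemma follows.
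\end{proof}

So $\Delta$ is an injective sectorial operator of angle zero. We use the holomorphic functional calculus for $\Delta$ and $D=\log\Delta$, as developed in \cite[Chapters 3 and 4]{Has06}. The operator $D$ is densely defined, its resolvent is bounded outside every strip $|\im z|\le\delta$, and $\|(z-D)^{-1}\|\le C/(|\im z|-\pi)$ for $|\im z|>\pi$. Let $H_0$ and $H_0^*$ be the common domains of all powers of $D$ and of its transpose. The operators $\Delta^{is}$ may be unbounded on $H$, but they act on $H_0$ and $H_0^*$, with orbits that are $O(e^{|s|})$.

Call $(x,\tilde x)\in A\times A$ an \emph{analytic pair} if $\eta x=\eta b$ and $b\xi=\tilde x\xi$ for some $b\in B$. In that case $(v,w)\mapsto(xv,wb)$ preserves $G$ and $(v,w)\mapsto(\tilde xv,wb)$ preserves $G'$. Hence
\begin{equation}\label{eq:leibniz}
\tilde x\Delta\subseteq\Delta x.
\end{equation}

\begin{lem}\label{lem:dense}
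For $\lambda>0$, the elements $x+\lambda\tilde x$, with $(x,\tilde x)$ an analytic pair, are weak-* dense in $A$.
\end{lem}
\begin{proof}
Let $\phi$ be a normal functional annihilating them. By the bipolar theorem, there are sequences $\nu_n\in H$ and $\theta_n\in H^*$, possibly unbounded, such that in norm
\[
\omega_{\nu_n,\eta}\to\phi\ \text{ and }\ \omega_{\xi,\theta_n}\to-\lambda\phi\ \text{ on }A,\qquad\omega_{\nu_n,\eta}-\omega_{\xi,\theta_n}\to0\ \text{ on }B.
\]
We drop the index $n$. For every bounded sequence $a$ in $A$,
\begin{equation}\label{eq:twist}
\theta a\xi=-\lambda\eta a\nu+o(1).
\end{equation}
Choose sequences $\alpha,\beta$ of norm $o(1)$ such that $(-\theta,t\eta,\beta)$ annihilates $B(t\xi,\nu,\alpha)$, where $t>0$ is fixed. Let $e$ be an idempotent of norm at most $K$ onto the closure of the latter space. Put $h_t=e_{11}$, $f_t=e_{22}$ and $q_t=e_{12}/t$. Up to $o(1)$,
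\[
q_t\nu=(1-h_t)\xi,\qquad\theta q_t=\eta f_t,\qquad\|(1-f_t)\nu\|\le Ct,\qquad\|\theta h_t\|\le Ct.
\]
Regard $h_t$ and $f_t$ as elements of the ultrapower. By \eqref{eq:twist}, $\psi(f_t)=-\lambda\psi(1-h_t)$. Moreover, for bounded $a$,
\begin{align*}
\psi(f_ta(1-f_{t'}))&=-\lambda\lim\eta q_ta(1-f_{t'})\nu=O(t'/t),\\
\psi(h_{t'}a(1-h_t))&=-\lambda^{-1}\lim\theta h_{t'}aq_t\xi=O(t'/t).
\end{align*}
Let $f$ and $h$ be the weak-* limits of $f_t$ and $h_t$ along an ultrafilter as $t\to0$. Both satisfy the hypothesis of Lemma \ref{lem:faithful}(1) in the ultrapower, where the pair is positive by Lemma \ref{lem:ultra}. Since $\psi(f)=-\lambda\psi(1-h)$ and $\lambda>0$, we get $\psi(f)=0$. That lemma now gives $\psi(fa)=0$ for all $a\in A$.

Let $\bar f_t\in A$ be the weak-* ultralimit of the sequence $f_t$. By cyclicity, $\bar f_t\to0$ weak-* along the ultrafilter in $t$. Finally,
\[
\phi(a)=\lim\bigl(\eta af_t\nu+\eta a(1-f_t)\nu\bigr)=\phi(a\bar f_t)+O(t),
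\]
so $\phi=0$.
\end{proof}

Let $\mathcal G$ be the space of smooth functions on $\R$ that, together with all their derivatives, decay faster than every exponential.

\begin{lem}\label{lem:commute}
For $x\in\mathrm B(H)$ and $k\in\mathcal G$, the formula
\[
\beta x_k\alpha=\int k(s)\,\beta\Delta^{-is}x\Delta^{is}\alpha\,ds,\quad\alpha\in H_0,\ \beta\in H_0^*,
\]
defines an operator $x_k$ preserving $H_0$, whose transpose preserves $H_0^*$. If $x\in A$, $b\in B$ and $k,l\in\mathcal G$, then $x_k$ and $b_l$ commute.
\end{lem}
\begin{proof}
Regard tensors $T=\alpha\otimes\beta$ as normal functionals on $\mathrm B(H)$, and write $\mathcal DT=\Delta\alpha\otimes\beta\Delta^{-1}$. For $\lambda>0$ and $\beta\in H_0^*$, define $R_\lambda T=\lambda(\lambda+\mathcal D)^{-1}T$ by
\[
R_\lambda T=\frac1{2\pi i}\int\lambda(\lambda+e^{-z}\Delta)^{-1}\alpha\otimes\beta(D^2+4)(z-D)^{-1}\frac{dz}{z^2+4},
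\]
integrating around the strip $|\im z|\le1$. Its norm is at most $C\|\alpha\|\|\beta(D^2+4)\|$, uniformly in $\lambda$. There is a symmetric formula when $\alpha\in H_0$, and the two agree when both apply. For $k\in\mathcal G$,
\[
\int k(s)e^{isz}\,ds=\int\frac{m(u)}{1+e^{z-u}}\,du,\quad|\im z|<\pi,
\]
where $m(u)=-\frac d{du}\int k(s)\frac{\sinh\pi s}{\pi s}e^{isu}\,ds$ is integrable. Hence $\beta x_k\alpha=\int m(u)(R_{e^u}T)(x)\,du$. The bounds on $R_\lambda$ show that $x_k$ maps $H_0$ into $H$. Since $[D,x_k]=-ix_{k'}$, it preserves $H_0$. The same holds for its transpose.

Now let $T$ be a finite sum of tensors, each with a factor in $H_0$ or in $H_0^*$, and suppose that $T$ annihilates $A$. For an analytic pair, \eqref{eq:leibniz} gives
\[
(R_\lambda T)(x)=\lambda(T-R_\lambda T)(\tilde x).
\]
Indeed, this is immediate when both factors have been smoothed by $e^{-\delta D^2}$, and it extends by continuity. So $R_\lambda T$ annihilates $x+\lambda\tilde x$, and hence $A$, by Lemma \ref{lem:dense}. The same is true for $B$, since interchanging the algebras replaces $\Delta$ by $\Delta^{-1}$.

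Apply this first to $x\alpha\otimes\beta-\alpha\otimes\beta x$, which annihilates $B$. We get $\beta b_lx\alpha=\beta xb_l\alpha$. This says that $b_l\alpha\otimes\beta-\alpha\otimes\beta b_l$ annihilates $A$. A second application gives $x_kb_l=b_lx_k$.
\end{proof}

\begin{prop}\label{prop:cyclic}
The system $(A,B,H)$ is good.
\end{prop}
\begin{proof}
We make the flow bounded by averaging the norm over a short time. For small $\eps>0$, put $\chi(s)=(2\eps)^{-1/2}\sech(s/\eps)$. Define maps into $L^2(\R,H)$ and its dual by
\[
(J\alpha)(s)=\chi(s)\Delta^{is}\alpha,\qquad(J'\beta)(s)=\chi(s)\beta\Delta^{-is},\quad\alpha\in H_0,\ \beta\in H_0^*.
\]
Then $(J'\beta)(J\alpha)=\beta\alpha$. The Fourier transform of $J\alpha$ is $t\mapsto\hat\chi(D-t)\alpha$, where $\hat\chi(z)=\frac12\sqrt{\pi\eps}\sech(\pi\eps z/2)$. Cauchy's formula on $|\im z|=1/(2\eps)$ gives
\[
\|\hat\chi(D-t)\hat\chi(D-t')\|\le C\eps e^{-\eps|t-t'|}.
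\]
By Schur's test, this kernel defines an operator $\Pi$ of norm at most $C$, independently of $\eps$. Since $\int\hat\chi(z-t)^2\,dt=1$, it is the idempotent onto $H_\eps=\ol{JH_0}$ whose kernel is the annihilator of $J'H_0^*$.

Put $\tilde A=L^\infty(\R)\bo A$ and $\tilde B=L^\infty(\R)\bo B$. These form a $K$-system, as one sees by averaging idempotents over the unitary group of $L^\infty(\R)$. Let $A_\eps$ and $B_\eps$ be the weak-* closed algebras on $H_\eps$ generated by $\Pi\tilde A$ and $\Pi\tilde B$. For $k\in\mathcal G$,
\[
\Pi(k\chi^{-2}\otimes x)J\alpha=Jx_k\alpha.
\]
So $A_\eps$ and $B_\eps$ are generated by the operators $x_k$ and $b_l$, and they commute by Lemma \ref{lem:commute}. If $Y\subseteq H_\eps^\infty$ is a $B_\eps$-submodule, and $e$ is an idempotent over $\tilde A$ onto $\ol{\tilde BY}$, then $\Pi e$ restricts to an idempotent onto $Y$. Hence $(A_\eps,B_\eps,H_\eps)$ is a $C$-system.

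We check the hypotheses of Proposition \ref{prop:flow}. The formula $(U_rF)(s)=\chi(s)\chi(s+r)^{-1}F(s+r)$ defines a strongly continuous group of bounded operators with $U_rJ=J\Delta^{ir}$. Conjugation by $U_r$ permutes the $x_k$, so it defines a flow $\sigma$ on $A_\eps$. The functional $\psi_\eps=\omega_{J\xi,J'\eta}$ is $\sigma$-invariant. For $k\in\mathcal G$, the operator $\int k(s)\Delta^{is}\,ds$ is bounded from $H$ to $H_\eps$ and from $H_\eps$ to $H$, where we identify $H_0$ with $JH_0$. It follows that $J\xi$ and $J'\eta$ are cyclic for both $A_\eps$ and $B_\eps$. So $\psi_\eps(xA_\eps)=0$ implies $x=0$.

Let $x$ be the smoothing of $x_0\in A_\eps$ by a Gaussian $k$. Then $xJ\xi=Jv$, and $(J'\eta)x=J'w$ on $H_\eps$, where $v\in H_0$ and $w\in H_0^*$. Also $\sigma_{-i}(x)J\xi=J\Delta v$. For $b\in B$,
\[
wb\xi=\psi_\eps(x_0b_k)=\psi_\eps(b_kx_0)=\eta bv.
\]
By \eqref{eq:G}, $(v,w)\in G$, and so $(\Delta v,w)\in G'$. If a second smoothing $y$ gives $(v_1,w_1)\in G$, then
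\[
\psi_\eps(xy)=wv_1=w_1\Delta v=\psi_\eps(y\sigma_{-i}(x)).
\]
By Proposition \ref{prop:flow}, each of these systems is good. By Proposition \ref{prop:uniform}, uniformly bounded changes of inner product make $A_\eps$ and $B_\eps$ commuting von Neumann algebras.

For $\alpha\in H_0$, we have $\|J\alpha-\chi\otimes\alpha\|\to0$ as $\eps\to0$. Hence $(1-\Pi)(\chi\otimes\alpha)\to0$ for every $\alpha\in H$. So $V\alpha=(\Pi(\chi\otimes\alpha))_\eps$ is an injective map into the ultraproduct of the spaces $H_\eps$. It intertwines $x\in A$ with $(\Pi(1\otimes x))_\eps$, and likewise for $B$. Proposition \ref{prop:criterion}(2) completes the proof.
\end{proof}

\section{The similarity of complete reduction algebras}\label{sec:main}

We can now combine the preceding results.

\begin{thm}\label{thm:main}
Every $K$-system is good. Hence every weak-* closed algebra with the complete reduction property and projection constant at most $K$ is similar to a self-adjoint algebra, by a similarity of condition number at most $C(K)$.
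\end{thm}
\begin{proof}
Since there is a largest good summand, it suffices to show that every nonzero system $(A,B,H)$ has a nonzero good summand. Take $(\mathcal A,\mathcal B,\mathcal H)$, $(\xi^+,\eta^+)$ and $V$ from Proposition \ref{prop:existence}, and let $z\mathcal H$ be the largest good summand of the ultrapower.

The corner given by Lemma \ref{lem:faithful}(2) is good, by Proposition \ref{prop:cyclic}. Since $(1-z)\mathcal H$ has no nonzero good corner, $z$ acts on this corner as the identity. Thus $\eta^+z\xi^+=1$, and Lemma \ref{lem:faithful}(1) gives $\eta^+=\eta^+z$. Since $\eta^+$ does not annihilate $\mathcal A\mathcal BVH$, we have $zV\ne0$. Proposition \ref{prop:criterion}(2), applied to $zV$, gives a nonzero good summand of $(A,B,H)$.

If $\mathcal S$ is as in Theorem \ref{thm:intro}, then $(\mathcal S',\mathcal S+\mathbb C1,H)$ is a $K$-system. By Proposition \ref{prop:uniform}, a similarity of condition number at most $C(K)$ makes $\mathcal S+\mathbb C1$ a von Neumann algebra. The image of $\mathcal S$ is a closed ideal in it, and is therefore self-adjoint.
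\end{proof}

\begin{cor}
Every unital weak-* closed algebra with the complete reduction property is hyperreflexive, with a distance constant depending only on its projection constant.
\end{cor}
\begin{proof}
By \cite{OAI26}, von Neumann algebras are hyperreflexive with a universal constant. A similarity changes the distance constant by a factor depending only on its condition number.
\end{proof}

The last corollary shows that the obstruction found in \cite{CFO14} disappears in the bidual.

\begin{cor}
Let $\mathfrak A$ be a unital operator algebra. Every submodule of every completely contractive Hilbert $\mathfrak A$-module has an invariant complement if and only if $\mathfrak A^{**}$ is completely isomorphic, as an algebra, to a von Neumann algebra.
\end{cor}
\begin{proof}
The algebra $\mathfrak A^{**}$ is the weak-* closure of $\mathfrak A$ in the universal representation of a C*-algebra containing it, so Theorem \ref{thm:main} gives one implication. Conversely, every completely contractive representation of $\mathfrak A$ extends normally to $\mathfrak A^{**}$ with the same invariant subspaces, and \cite{Haa83} applies.
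\end{proof}

\begin{thebibliography}{CFO14}

\bibitem[Arv75]{Arv75} W. Arveson, \emph{Interpolation problems in nest algebras}, J. Funct. Anal. 20 (1975).

\bibitem[CFO14]{CFO14} Y. Choi, I. Farah and N. Ozawa, \emph{A nonseparable amenable operator algebra which is not isomorphic to a C*-algebra}, Forum Math. Sigma 2 (2014).

\bibitem[CS95]{CS95} E. Christensen and A. M. Sinclair, \emph{Module mappings into von Neumann algebras and injectivity}, Proc. London Math. Soc. 71 (1995).

\bibitem[CM16]{CM16} R. Clou\^atre and L. W. Marcoux, \emph{Residual finite dimensionality and representations of amenable operator algebras}, arXiv:1612.01050.

\bibitem[FK13]{FK13} A. H. Fuller and M. Kennedy, \emph{Isometric tuples are hyperreflexive}, Indiana Univ. Math. J. 62 (2013), arXiv:1206.5568.

\bibitem[Gif97]{Gif97} J. A. Gifford, \emph{Operator algebras with a reduction property}, Ph.D. thesis, Australian National University, 1997, arXiv:1311.3822.

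\bibitem[Gif06]{Gif06} J. A. Gifford, \emph{Operator algebras with a reduction property}, J. Aust. Math. Soc. 80 (2006).

\bibitem[Haa83]{Haa83} U. Haagerup, \emph{Solution of the similarity problem for cyclic representations of C*-algebras}, Ann. of Math. 118 (1983).

\bibitem[Has06]{Has06} M. Haase, \emph{The functional calculus for sectorial operators}, Birkh\"auser, 2006.

\bibitem[HN75]{HN75} G. Harder and M. S. Narasimhan, \emph{On the cohomology groups of moduli spaces of vector bundles on curves}, Math. Ann. 212 (1975).

\bibitem[HS84]{HS84} P. de la Harpe and G. Skandalis, \emph{D\'eterminant associ\'e \`a une trace sur une alg\`ebre de Banach}, Ann. Inst. Fourier 34 (1984).

\bibitem[Ken13]{Ken13} M. Kennedy, \emph{The structure of an isometric tuple}, Proc. London Math. Soc. 106 (2013), arXiv:1001.3182.

\bibitem[Lan79]{Lan79} M. B. Landstad, \emph{Duality theory for covariant systems}, Trans. Amer. Math. Soc. 248 (1979).

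\bibitem[MP16]{MP16} L. W. Marcoux and A. I. Popov, \emph{Abelian, amenable operator algebras are similar to C*-algebras}, Duke Math. J. 165 (2016), arXiv:1311.2982.

\bibitem[OAI26]{OAI26} OpenAI, \emph{Kadison's similarity theorem through uniform derivation estimates}, preprint, 2026, github.com/openai/math.

\bibitem[Pau02]{Pau02} V. Paulsen, \emph{Completely bounded maps and operator algebras}, Cambridge University Press, 2002.

\bibitem[Q26]{Q26} \emph{Quasinilpotent and quasidiagonal operators without invariant subspaces on real and complex Hilbert spaces}, preprint, 2026, arXiv:2612.11974.

\bibitem[RW83]{RW83} R. Rochberg and G. Weiss, \emph{Derivatives of analytic families of Banach spaces}, Ann. of Math. 118 (1983).

\bibitem[Tak73]{Tak73} M. Takesaki, \emph{Duality for crossed products and the structure of von Neumann algebras of type III}, Acta Math. 131 (1973).

\bibitem[vD74]{vD74} A. Van Daele, \emph{A new approach to the Tomita--Takesaki theory of generalized Hilbert algebras}, J. Funct. Anal. 15 (1974).

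\end{thebibliography}

\end{document}
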